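\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\let\nc\newcommand
\let\dmo\DeclareMathOperator
\nc\fo{\mathfrak{o}}\nc\fm{\mathfrak{m}}
\nc\Q{\mathbb{Q}}\nc\Z{\mathbb{Z}}\nc\F{\mathbb{F}}\nc\PP{\mathbb{P}}
\nc\Ql{\Q_\ell}\nc\LL{\mathbb{L}}\nc\one{\mathbf{1}}
\nc\HM{H_{\mathcal M}}
\nc\cA{\mathcal{A}}\nc\cF{\mathcal{F}}\nc\cK{\mathcal{K}}\nc\cL{\mathcal{L}}
\nc\cM{\mathcal{M}}\nc\cN{\mathcal{N}}\nc\cO{\mathcal{O}}\nc\cP{\mathcal{P}}
\nc\cU{\mathcal{U}}\nc\cV{\mathcal{V}}\nc\cW{\mathcal{W}}\nc\cX{\mathcal{X}}
\nc\Ubar{\overline U}\nc\Ybar{\overline Y}\nc\Vbar{\overline V}
\nc\Xt{\widetilde X}\nc\Yt{\widetilde Y}
\dmo{\Spec}{Spec}\dmo{\Hom}{Hom}\dmo{\End}{End}\dmo{\Sym}{Sym}
\dmo{\ch}{ch}\dmo{\DM}{DM}\dmo{\Log}{Log}\dmo{\Chow}{Chow}\dmo{\Gr}{Gr}
\renewcommand{\labelenumi}{(\roman{enumi})}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
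\newtheorem{lem}[subsection]{Lemma}
\newtheorem{corol}[subsection]{Corollary}
\newtheorem{conj}[subsection]{Conjecture}

\title{Integral elements of $K$-theory and algebraic cycles over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
The notions of integrality in $K$-theory due to Beilinson and to
Bloch--Kato are conjectured to agree. We show that if they agree for $K_1$
of smooth projective varieties over $\Q$, then for every smooth projective
variety over a finite field rational and homological equivalence coincide,
the Chow motive is finite-dimensional, and the Lefschetz standard conjecture
holds. This is a converse to a theorem of Jannsen. The main step is an
unconditional construction of elements of $K_1$ in characteristic zero with
prescribed boundary in characteristic $p$.
\end{abstract}

\section{Introduction}

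The integral part of the $K$-theory of a variety over a number field can be
defined by regular models or by Galois cohomology. Jannsen proved that the
two definitions agree if one grants the main conjectures on cycles over
finite fields, together with the monodromy-weight conjecture. A proof is given
by Scholl in \cite{SII}, along with an unconditional comparison for products
of curves. Our aim is to prove the following result in the opposite
direction. Throughout, $p$ and $\ell$ are distinct primes, $k$ is an
algebraic closure of $\F_p$, and all $K$-groups and Chow groups are tensored
with $\Q$.

\begin{thm}\label{thm:main}
Suppose that for every smooth projective $U/\Q$, every element of $K_1U$
whose $\ell$-adic Abel--Jacobi class is unramified at $p$ is integral at $p$.
Then for every smooth projective $Y/k$:
\begin{enumerate}
\item the Chow motive of $Y$ is finite-dimensional in the sense of Kimura and
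O'Sullivan;
\item the standard conjecture of Lefschetz type holds for $Y$;
\item the cycle class map $CH^*(Y)\to H^{2*}(Y,\Ql(*))$ is injective.
\end{enumerate}
\end{thm}

(The variety $Y$ is not assumed to lift to characteristic zero, and the Tate
conjecture is not assumed. For (i) and (ii) the weaker hypothesis (Int) below
is enough.)

We begin with the definitions. For $U$ smooth and projective over $\Q$, not
necessarily geometrically connected, put $\HM^i(U,n)=K^{(n)}_{2n-i}U$. If $U$
has a regular model, proper and flat over $\Z_{(p)}$, an element is
\emph{integral at $p$} if it extends to the model. In general one asks that
its pullback to a regular alteration should extend. This does not depend on
the alteration, and can be tested over finite extensions of $\Q_p$
\cite[\S1]{SI}. The group $K_1U$ is the sum of the $\HM^{2m+1}(U,m+1)$, and
on each of these there is an Abel--Jacobi map
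\[
AJ_\ell\colon \HM^{2m+1}(U,m+1)\to H^1(\Q,H^{2m}(\Ubar,\Ql(m+1))).
\]
Restricting $AJ_\ell(x)$ to an inertia group $I$ at $p$ gives an element
\[
\rho(x)\in H^1(I,H^{2m}(\Ubar,\Ql(m+1)))=H^{2m}(\Ubar,\Ql(m))_I,
\]
and $x$ is \emph{unramified at $p$} if $\rho(x)=0$. Integral elements are
unramified. We shall consider three statements.

\begin{conj}\label{conj}
For every smooth projective $U/\Q$:
\begin{itemize}
\item[\rm(Int)] if $x\in K_1U$ and $AJ_{\ell'}(x)=0$ for every prime $\ell'$,
then $x$ is integral at $p$;
\item[\rm(Unr)] if $x\in K_1U$ and $\rho(x)=0$, then $x$ is integral at $p$;
\item[\rm(Sur)] for every $m$, the classes $\rho(x)$ span the generalised
$1$-eigenspace of Frobenius on $H^{2m}(\Ubar,\Ql(m))_I$.
\end{itemize}
\end{conj}

Here (Int) is a weak consequence of the equality
$H_{\mathcal M,f}=H_{\mathcal M/\Z}$ which underlies the conjectures of Bloch
and Kato \cite{BK}, \cite[1.2(i)]{SII}. The statement (Unr), which implies
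(Int), is the hypothesis of Theorem \ref{thm:main}. It goes back to
\cite[4.0(b)]{BeH}, and is contained in \cite[Conjecture 1.2]{SII} for the
ring $\Z_{(p)}$. The last statement is the non-archimedean counterpart of the
surjectivity of Beilinson's regulator (compare \cite{Co,Sr}); it is used only
in \ref{cor}(iv).

By the \emph{Tate conjecture} we mean that, for $Y$ smooth and projective over
a finite subfield of $k$, the generalised $1$-eigenspace of Frobenius on
$H^{2m}(\Ybar,\Ql(m))$ is spanned by classes of cycles on $Y$. The
\emph{Tate--Parshin conjecture} \cite[2.6]{SII} is the input to Jannsen's
theorem. It says that Frobenius is semisimple, that $CH^*(Y)\otimes\Ql$ maps
isomorphically to the Frobenius invariants, and that $K_aY=0$ for $a>0$.

\begin{corol}\label{cor}
\begin{enumerate}
\item Beilinson's conjecture, that rational and numerical equivalence agree
over $k$, holds if and only if {\rm(Unr)} holds and $\ell$-adic homological
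equivalence agrees with numerical equivalence over $k$.
\item Assume {\rm(Int)}. If $Y$ is smooth and projective of dimension $d$ over
a finite subfield of $k$, then $\HM^i(Y,n)=0$ for $n\ge d-1$ and $i\ne2n$. In
particular Parshin's conjecture holds for $d\le3$. Moreover the Bass--Tate
conjecture holds in characteristic $p$: the Milnor group $K^M_n$ of a field
of transcendence degree $<n$ over $\F_p$ is torsion.
\item The Tate--Parshin conjecture is equivalent to the conjunction of
{\rm(Int)} and the Tate conjecture.
\item {\rm(Int)} and {\rm(Sur)} together imply the Tate--Parshin conjecture.
\end{enumerate}
\end{corol}

So the conjectures over finite fields cannot be avoided in a proof of the
comparison, and by (iv) they all follow from conjectures about $K_1$ over
$\Q$. We do not prove any part of Conjecture \ref{conj}. Nor can we deduce
from (Unr) alone that homological and numerical equivalence agree, or that
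Parshin's conjecture holds in dimension $>3$.

To make use of (Unr) one needs elements of $K_1$ whose boundary is known
exactly. They are supplied by the next theorem, which is unconditional. We
identify $K_0Y$ with $CH^*(Y)$ by the Chern character.

\begin{thm}\label{thm:bdy}
Let $Y/k$ be smooth, projective and connected of dimension $2m>0$, and let
$y\in CH^m(Y)$ restrict to zero on a smooth very ample divisor. Then there
exist a number field in which $p$ is inert, a model of $(Y,y)$ over the
residue field, and a scheme $\Xt$, projective and flat of relative dimension
$2m$ over the local ring at $p$, such that:
\begin{enumerate}
\item the special fibre contains disjoint copies $Y_+$, $Y_-$ of $Y$, along
which $\Xt$ is regular, and $Y_+\setminus D'$ is open in the special fibre
for a smooth ample divisor $D'\subset Y$;
\item some $\xi\in K_1(\Xt\setminus(Y_+\cup Y_-))$ has boundary
$(y,-y)\in K_0Y_+\oplus K_0Y_-$.
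\end{enumerate}
\end{thm}

Elements of $K_1$ whose boundaries are cycles that do not lift have been
constructed on particular surfaces: by Mildenhall \cite{Mi} and Spie\ss{}
\cite{Sp} on products of elliptic curves, and by Sreekantan \cite{Sr} on
abelian surfaces. In those papers the generic fibre is given in advance. Here
$Y$ is arbitrary and the generic fibre is built to fit it. Two ingredients of
the construction are familiar. One is that infinitesimal obstructions vanish
along a divisor with very ample conormal bundle (see \cite[\S11]{BHM} for a
use in mixed characteristic, and \cite{Ar} for algebraisation). The other is
Bertini's theorem for hypersurfaces containing a subscheme \cite{KA}.

Parts (i) and (ii) of Theorem \ref{thm:main} are proved by applying (Int) to
the product of $p\in K_1\Q$ with a homologically trivial projector. The idea
of transporting finiteness properties of motives by nearby cycles is Ayoub's
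\cite{AyC}; see also \cite{BoK}. The passage from finite-dimensionality to
$K$-groups over finite fields follows Soul\'e \cite{So}, Geisser \cite{Ge}
and Kahn \cite{Ka}.

In the next section we reduce Theorem \ref{thm:main} to two propositions,
which are proved in \S\ref{sec:mot} and \S\ref{sec:bdy}.

\section{Preliminaries}\label{sec:prelim}

Motives are contravariant, $\LL$ is the Lefschetz motive, and homological
equivalence is $\ell$-adic. Any finite collection of varieties and cycles
over $k$ is defined over some $\F_q$, which we enlarge when necessary. This
is harmless, since Chow groups inject under extension of the base field. We
shall use the following facts.

\medskip\noindent(a) The Frobenius endomorphism $\pi$ commutes with all
morphisms of Chow motives over $\F_q$, and acts on $\HM^i(Y,n)$ as $q^n$
\cite{So}. The K\"unneth projectors are algebraic \cite{KM}, so homological
and numerical motives are graded by weight. Numerical motives form a
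semisimple category, and numerically trivial endomorphisms of homological
motives are nilpotent \cite{JN}. If $\pi$ is algebraic over $\Q$ on a motive
$M$, then $M$ is functorially the direct sum of summands $M_\alpha$. Here
$\alpha$ runs over algebraic numbers up to conjugacy, and the minimal
polynomial of $\alpha$, evaluated at $\pi$, is nilpotent on $M_\alpha$.

\medskip\noindent(b) In a pseudo-abelian rigid tensor category with
$\End(\one)=\Q$, an object is \emph{finite-dimensional} if it is the sum of
an object killed by some $\Lambda^r$ and one killed by some $\Sym^r$. Such
objects are stable under sums, tensor products and direct summands. Their
endomorphisms are algebraic over $\Q$, and the numerically trivial ones are
nilpotent \cite{Ki}, \cite[\S9]{AK}.

\medskip\noindent(c) Write $\DM(-)$ for triangulated motives with rational
coefficients \cite{CD}. For a variety $f\colon V\to\Spec\F_q$ put
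$h(V)=f_*\one$ and $h_c(V)=f_!\one$. The weight complex is an exact symmetric
monoidal functor $t$ from constructible motives to $K^b(\Chow)$, which is the
identity on Chow motives \cite{Bo,BoZ,Ao}. If $V$ is proper, then $th(V)$ is
represented by a complex in degrees $\ge0$. If $tM=C$, there is a spectral
sequence $E_1^{ab}=H^b(C^a)\Rightarrow H^{a+b}(M)$ in $\ell$-adic cohomology.

\medskip\noindent(d) Let $Y/\F_q$ be smooth, projective and geometrically
connected of dimension $d\ge2$, and let $\alpha$ be an algebraic number. Then
over some $\F_{q^e}$ there is a smooth hypersurface section $D$ such that
$\alpha^e$ is not an eigenvalue of Frobenius on
$H^{d-1}(\overline D)/H^{d-1}(\Ybar)$. This is Deligne's theorem on the
greatest common divisor \cite[4.5.1]{De}, applied to the polynomial
$(1-\alpha T)\det(1-\pi T\mid H^{d-1}(\Ybar))$.

\medskip
The two propositions are the following.

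\begin{prop}\label{prop:affine}
Assume {\rm(Int)}. Let $V/\F_q$ be smooth and affine of pure dimension $d$.
After enlarging $\F_q$, there is an object $C$ of $K^b(\Chow)$ such that:
\begin{enumerate}
\item the canonical map $th_c(V)\to th(V)$ factors through $C$;
\item $\Lambda^r(C[d])=0$ for some $r$;
\item if $C$ is viewed as a complex of numerical motives, its cohomology in
degree $0$ is pure of weight $d$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:support}
Assume {\rm(Unr)}. Let $Y$ and $y$ be as in Theorem \ref{thm:bdy}, with $y$
homologically trivial. Then $y$ is the direct image of a class on a smooth
ample divisor of $Y$.
\end{prop}

We use \ref{prop:affine} for the complement $V$ of a smooth ample divisor
$i\colon D\to Y$. In this case
\[
th_c(V)=\bigl[h(Y)\xrightarrow{i^*}h(D)\bigr],\qquad
th(V)=\bigl[h(D)\otimes\LL\xrightarrow{i_*}h(Y)\bigr],
\]
with $h(Y)$ in degree $0$, where the canonical map is the identity. Therefore,
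for morphisms $a\colon M\to h(Y)$ and $b\colon h(Y)\to M'$ of Chow motives,
\begin{equation}\label{eq:factor}
i^*a=0\ \text{ and }\ bi_*=0\quad\Longrightarrow\quad
ba\text{ factors through }C.
\end{equation}
The same holds for numerical motives.

\begin{proof}[Proof of Theorem \ref{thm:main}(i), (ii), assuming {\rm(Int)}]
We use induction on $d=\dim Y$. Both assertions are known for $d\le1$, so let
$Y$ be connected with $d\ge2$. Let $L$ be the Lefschetz operator of any ample
class, and let $D$ denote a smooth divisor in a multiple of this class.

\emph{Step 1: $\pi$ is algebraic on the Chow motive $h(Y)$.} By induction and
(b), there are non-zero polynomials $Q$ and $R$ with $Q(\pi)=0$ on
$h(D)\oplus h(D)\otimes\LL$ and $R(\pi)=0$ on $C$. Apply \eqref{eq:factor}
with $a=b=Q(\pi)$. It gives $R(\pi)Q(\pi)^2=0$ on $h(Y)$.

\emph{Step 2: weak Lefschetz.} In this step and the next, motives are
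numerical. Let $j\le d-1$, and let $K$ be the kernel of
$i^*\colon h^j(Y)\to h^j(D)$. By induction the Lefschetz operator $i^*i_*$ of
$D$ is injective on $h^{j-2}(D)\otimes\LL$. So $K$ meets the image of $i_*$
trivially, and there is a retraction $b\colon h(Y)\to K$ with $bi_*=0$. By
\eqref{eq:factor} the identity of $K$ factors through $C$, and
\ref{prop:affine}(iii) gives $K=0$.

Comparing Betti numbers, we see that $i^*$ is an isomorphism in weights
$\le d-2$. By hard Lefschetz for $D$ it is then surjective in weights $\ge d$.
Dually, $i_*$ is injective on $h^j(D)\otimes\LL$ for $j\ne d-1$.

\emph{Step 3: hard Lefschetz.} For $j\le d-2$ the map $L^{d-j}$ on $h^j(Y)$
is a non-zero multiple of $i_*L^{d-1-j}i^*$, so it is injective. For $j=d-1$
we treat one $\alpha$ at a time. Suppose that $\alpha$ is not an eigenvalue
on $H^{d-1}(\overline D)/H^{d-1}(\Ybar)$. Then neither are its conjugates,
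and by Step 2
\[
i^*\colon h^{d-1}(Y)_\alpha\to h^{d-1}(D)_\alpha
\]
is an isomorphism. If the target is non-zero then $q^{d-1}/\alpha=\bar\alpha$,
so the target is its own Poincar\'e dual. Hence $i_*$ is injective on
$h^{d-1}(D)_\alpha\otimes\LL$, and $L$ is injective on $h^{d-1}(Y)_\alpha$.
By (d) such a $D$ exists after replacing $(q,\alpha)$ by $(q^e,\alpha^e)$,
and this replacement can only enlarge the $\alpha$-part.

Thus every $L^{d-j}\colon h^j(Y)\otimes\LL^{d-j}\to h^{2d-j}(Y)$ is
injective, and hence an isomorphism since the dimensions agree. By (a) it is
an isomorphism of homological motives. This proves (ii).

\emph{Step 4: finite-dimensionality.} By Step 1 it is enough to treat each
Chow motive $h(Y)_\alpha$. At most one of $\alpha$ and $\alpha/q$ is a Weil
number of weight $d-1$. So by (d) we may assume that neither is an eigenvalue
on $H^{d-1}(\overline D)/H^{d-1}(\Ybar)$. By Steps 2 and 3, the maps
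\[
i^*\colon h(Y)_\alpha\to h(D)_\alpha,\qquad
i_*\colon(h(D)\otimes\LL)_\alpha\to h(Y)_\alpha
\]
are then respectively surjective and injective modulo numerical equivalence.
As $h(D)$ is finite-dimensional, (b) shows that $i^*$ has a section $s$ and
$i_*$ a retraction $s'$ in the category of Chow motives. Put $a=1-si^*$ and
$b=1-i_*s'$ on $h(Y)_\alpha$. By \eqref{eq:factor}, $ba$ factors through $C$,
while $1-ba$ factors through $h(D)\oplus h(D)\otimes\LL$. So $h(Y)_\alpha$ is
a direct summand of the finite-dimensional object
$C\oplus h(D)\oplus h(D)\otimes\LL$ of $K^b(\Chow)$. Since $\Chow$ is a full
pseudo-abelian subcategory, (i) follows.
\end{proof}

Once (i) is known, the characteristic polynomial of $\pi$ on $H^*(\Ybar)$,
evaluated at $\pi$, is nilpotent on $h(Y)$. Sorting the $\alpha$ by weight
gives a functorial decomposition $h(Y)=\bigoplus h^j(Y)$ of Chow motives, and
by (a)
\begin{equation}\label{eq:weights}
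\HM^i(Y,n)=\HM^i(h^{2n}(Y)_{q^n},n).
\end{equation}
By (ii) and (b), $L^{d-j}\colon h^j(Y)\otimes\LL^{d-j}\to h^{2d-j}(Y)$ is an
isomorphism of Chow motives. In particular
\begin{equation}\label{eq:hl}
L^{d-2m}\colon CH^m(Y)\overset{\sim}\longrightarrow CH^{d-m}(Y)
\qquad(2m\le d).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
Let $Y$ be connected of dimension $d>0$, and let $y\in CH^m(Y)$ be
homologically trivial. By induction on $d$, the restriction of $y$ to a
smooth hyperplane section vanishes, so $Ly=0$. If $2m<d$, then $y=0$ by
\eqref{eq:hl}. If $2m>d$, then $y=L^{2m-d}y'$ with $y'$ homologically trivial,
and $y'=0$ by the first case.

If $2m=d$, then Proposition \ref{prop:support} gives $y=i_*z$, where
$i\colon D'\to Y$ is a smooth ample divisor and $z\in CH^{m-1}(D')$. The map
$i_*$ is injective on $H^{d-2}(D')$, by the weak and hard Lefschetz theorems.
So $z$ is homologically trivial, and it vanishes by induction.
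\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}(i)--(iii)]
(i) One implication is Theorem \ref{thm:main}. Conversely, assume Beilinson's
conjecture and let $\rho(x)=0$. By \cite{dJ} and \cite[\S1]{SI} we may suppose
that $U$ is the generic fibre of a projective strictly semistable scheme $X$
over the integers of a $p$-adic field. Let $Y_0$ be the disjoint union of the
components of the special fibre $X_s$, and $Y_1$ that of their pairwise
intersections. Then $CH_*(X_s)$ is the cokernel of the Gysin map
$\delta\colon CH_*(Y_1)\to CH_*(Y_0)$. Let $z\in CH_*(Y_0)$ represent the
boundary $\partial x$. By \cite[2.2]{SII} the $\ell$-adic homology class of
$\partial x$ is the image of $\pm\rho(x)$, so it vanishes. By weights, the
class of $z$ therefore lies in the image of $\delta$ on homology. Chow
motives are now semisimple, so there is a correspondence $\epsilon$ with
$\delta\epsilon\delta=\delta$. Then $z-\delta\epsilon z$ is homologically
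trivial, hence zero. So $\partial x=0$, and $x$ is integral.

(ii) By \eqref{eq:weights}, $\HM^*(Y,n)=0$ for $n>d$. If $d/2\le n\le d$, the
Lefschetz isomorphism identifies $\HM^i(Y,n)$ with $\HM^{i-4n+2d}(Y,d-n)$.
The first assertion now follows from the known cases $n=0,1$. By alterations
and localisation, the vanishing for $n>d$ extends to all smooth varieties of
dimension $d$. Passing to the generic point gives the assertion on Milnor
$K$-theory.

(iii) The Tate--Parshin conjecture implies the Tate conjecture and
Beilinson's conjecture, and so implies (Int) by (i). Conversely, assume (Int)
and the Tate conjecture. The latter, for $Y\times Y$, shows that Frobenius is
semisimple. It also shows that the cohomology of $h^{2n}(Y)_{q^n}$ and of its
dual is spanned by algebraic classes. So this motive is the sum of copies of
$\LL^n$ and of a motive without cohomology, which vanishes by (b). Now apply
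\eqref{eq:weights}.
\end{proof}

\section{Nearby motives}\label{sec:mot}

In this section we prove Proposition \ref{prop:affine}. Let $F$ be a finite
extension of $\Q_p$, with ring of integers $\fo_F$, uniformiser $\varpi$ and
residue field $\kappa$. For a separated $\fo_F$-scheme $X$ of finite type,
let $i$ and $j$ be the inclusions of the special and generic fibres. The
Kummer motive over $F$ is defined by the triangle
\[
\one\longrightarrow\cK\overset{\nu}\longrightarrow\one(-1)
\overset{\varpi}\longrightarrow\one[1],
\]
and $\Log$ is the algebra $\varinjlim\Sym^a\cK$. The map $\nu$ extends to a
derivation $\Log\to\Log(-1)$, whose $a$-th power is $a!\,\nu^{\otimes a}$ on
$\Sym^a\cK$. Hence
\begin{equation}\label{eq:log}
\cK(1)^{\otimes a}\xrightarrow{\nu^{\otimes a}}\one\longrightarrow\Log
\quad\text{factors through }\Log(a).
\end{equation}
The unipotent nearby cycle functor is
$\Upsilon_X(M)=i^*j_*(M\otimes\Log)$. For $X=\Spec\fo_F$ we omit the
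subscript, and write $\chi=i^*j_*$. We need these results of Ayoub
(\cite[\S3.6]{AyT} and \cite[\S\S10--11]{AyE}; see also \cite{BGV}).
\begin{itemize}
\item The functors $\Upsilon_X$ commute with smooth pullback and proper
direct image, and $\Upsilon(\one)=\one$.
\item The functors $\chi$ and $\Upsilon$ preserve constructibility and are
lax symmetric monoidal, compatibly with the map $\chi\to\Upsilon$.
\item Let $M$ be constructible and $r\ge1$. After replacing $F$ by a finite
extension, the map $\Upsilon(M)^{\otimes r}\to\Upsilon(M^{\otimes r})$ is an
isomorphism, and $\Upsilon(M)$ has the same $\ell$-adic Betti numbers as $M$.
\end{itemize}

Integrality enters through the following lemma.

\begin{lem}\label{lem:kill}
Let $P$ be a Chow motive over $F$, and let $x\colon\one\to E$ be the unit of
the algebra $E=P\otimes P^\vee$. Suppose that $E$ is a direct summand of
$h(\cW_F)(n)[2n]$ for a proper $\fo_F$-scheme $\cW$, and that
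$x\cup\varpi\in\HM^{2n+1}(\cW_F,n+1)$ extends to a morphism
$\one\to\one(n+1)[2n+1]$ in $\DM(\cW)$. Then $t\Upsilon(P)=0$.
\end{lem}

\begin{proof}
For constructible $M$ put $\Phi(M)=\Hom_{K^b(\Chow)}(\one,t\chi M)$. This is
a homological functor with products, and $\Phi(E)$ is a ring, with unit $1_E$
say. Consider the exact sequence
\[
\Phi(E\otimes\cK(1))\overset{\nu}\longrightarrow\Phi(E)
\overset{\varpi}\longrightarrow\Phi(E(1)[1]).
\]
By hypothesis and proper base change, the image of $1_E$ in the last group
factors through the weight complex of $h(\cW_\kappa)(n+1)[2n+1]$. By
\S\ref{sec:prelim}(c) this complex lies in degrees $\ge1$, so the image is
zero. Hence $1_E=\nu(v)$ for some $v$.

For every $a$, the element $v^a\in\Phi(E\otimes\cK(1)^{\otimes a})$ then maps
to $1_E^a=1_E$. By \eqref{eq:log}, the unit $\one\to t\Upsilon(E)$ factors
through
\[
t(\Upsilon(E)(a))=t\Upsilon(E)\otimes\LL^{-a}[-2a].
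\]
For large $a$ this complex is zero in degree $0$. So the unit of the algebra
$t\Upsilon(E)$ is zero, and the unital module $t\Upsilon(P)$ vanishes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:affine}]
Choose a number field $F_0$ in which $p$ is inert with residue field $\F_q$,
and let $\fo_0$ be its local ring at $p$. Lift $V$ to a smooth affine
$\fo_0$-scheme $\cV$ of relative dimension $d$ \cite[07M8]{St}. Resolve the
singularities of a projective closure of $\cV_{F_0}$. This gives a smooth
projective $Z\supset\cV_{F_0}$, with a very ample line bundle $\cM$ and a
section $g$ of $\cM$ which is invertible on $\cV_{F_0}$. The sections $G$ of
$\cM^2$ with $G/g^2\in p\,\cO(\cV)$ are Zariski dense, so we may choose one
for which $g^2+4G$ defines a smooth divisor. Let $U\to Z$ be the smooth double
cover
\[
z(z-g)=G,
\]
and let $M$ be the anti-invariant part of $h(U)$. The cohomology of $M$ is
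that of a rank one local system on the affine complement of the branch
divisor, and is the same with or without compact supports. So it is
concentrated in degree $d$. Let $r-1$ be its dimension. Put $P=\Lambda^rM$ if
$d$ is even and $P=\Sym^rM$ if $d$ is odd. Then $P$ has no cohomology.

The projector defining $P$ is therefore a homologically trivial cycle $x$ on
$W=U^r\times U^r$. Regard $W$ as a variety over $\Q$. For every prime $\ell'$,
the classes of $x$ and of $p\in K_1\Q$ in continuous $\ell'$-adic cohomology
lie in the first step of the Hochschild--Serre filtration. Their product lies
in the second step, so $AJ_{\ell'}(x\cup p)=0$. By (Int), the pullback of
$x\cup p$ extends to a regular projective model $\cW/\fo_0$ of an alteration
of $W$. The pullback of the cycle $x$ extends too.

Choose a $p$-adic field $F\supset F_0$ for which the last of the properties
listed above holds for $M$ and $r$. Since $p=u\varpi^e$ with $u$ a unit,
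$x\cup\varpi$ extends to $\cW\otimes_{\fo_0}\fo_F$. Lemma \ref{lem:kill} gives
$t\Upsilon(P)=0$. So $C=t\Upsilon(M)$ satisfies $\Lambda^r(C[d])=0$, which is
(ii).

For (i), let $\cU\to\cV$ be the cover $w(w-1)=G/g^2$. Its generic fibre is
open in $U$, and it is smooth along its special fibre $V\sqcup V$. Glue $\cU$
to $U$ along the generic fibre. The result is separated, so it is dense and
open in a proper flat model $\cX$ of $U$. By taking the closure of a graph we
may assume that the involution extends to $\cX$. The restriction of
$\Upsilon_{\cX}(\one)$ to the open set $V\sqcup V$ is $\one$. Hence the
canonical map $h_c(V\sqcup V)\to h(V\sqcup V)$ factors equivariantly through
$\Upsilon(h(U))$. Taking anti-invariant parts gives (i).

For (iii), view $C$ as a complex of homological motives. If a differential is
not numerically trivial, then by \S\ref{sec:prelim}(a) we can split off a
non-zero contractible complex. So we may assume that all differentials are
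numerically trivial. Put $n_{ab}=\dim H^b(C^a)$. Modulo numerical equivalence
$C[d]$ is now a direct sum of objects of categorical dimension
$(-1)^{a+b+d}n_{ab}$, each killed by $\Lambda^r$. If an object has dimension
$n$, its $r$-th exterior power has dimension $\binom nr$, which vanishes only
for $0\le n<r$. Applying this to the summands and then to their sum, we find
that $n_{ab}=0$ for $a+b+d$ odd, and that $\sum n_{ab}\le r-1$. On the other
hand, the spectral sequence of \S\ref{sec:prelim}(c) gives
\[
\sum_{a+b=d}n_{ab}\ge\dim H^d(\Upsilon M)=r-1.
\]
So $n_{ab}=0$ unless $a+b=d$. The case $a=0$ is (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}(iv)]
By \ref{cor}(iii) it is enough to prove the Tate conjecture, and we may
enlarge the finite field. We use induction on $d=\dim Y$. Let $\gamma$ lie in
the generalised $1$-eigenspace of $H^{2m}(\Ybar,\Ql(m))$, and let $D$ be a
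smooth hyperplane section. Then $\gamma|_D$ is algebraic, and so is
$L\gamma$. By \ref{thm:main}(ii) this settles every case except that in which
$2m=d$ and $\gamma$ is primitive.

In that case $\gamma$ lifts to the generalised $1$-eigenspace of
$H^d_c(\Vbar,\Ql(m))$, where $V=Y\setminus D$. With $U$ and $\cX$ as above,
the canonical map factors as
\[
H^d_c(\Vbar,\Ql(m))\to H^d(\Ubar,\Ql(m))_I\to H^d(\Vbar,\Ql(m)).
\]
By \cite[2.2]{SII} the second arrow takes $\rho(x)$ to the class of
$\pm\partial x|_V$. So (Sur) shows that $\gamma|_V$ is algebraic. Thus
$\gamma$ differs from an algebraic class by the direct image of a generalised
eigenvector on $D$, and the latter is algebraic by induction.
\end{proof}

\section{Prescribed boundaries}\label{sec:bdy}

It remains to prove Theorem \ref{thm:bdy} and Proposition
\ref{prop:support}. Let $\fo$ be the union of a tower of finite \'etale local
$\Z_{(p)}$-algebras whose residue fields exhaust $k$. It is an excellent
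discrete valuation ring with uniformiser $p$ and residue field $k$. We make
the construction over $\fo$; it then descends to a finite level of the tower.
Special fibres are denoted by a subscript $s$.

Fix $Y\subset\PP^r_k$ and a smooth hyperplane section $D=\{\sigma=0\}$ with
$y|_D=0$, where $\sigma$ is one of the coordinates. We shall find a class in
$K_0\Xt$ which restricts to $(y,-y)$ and is unchanged by tensoring with
$\cO(Y_+ +Y_-)$.

\begin{lem}\label{lem:bundles}
There are vector bundles $E_1$, $E_2$ on $Y$, of rank $e\ge m$, with
$E_1|_D\simeq E_2|_D$ and $\ch E_1-\ch E_2\in\Q^\times y$.
\end{lem}

\begin{proof}
Rational $K$-theory of $\F_p$-schemes satisfies Mayer--Vietoris for closed
covers \cite[9.8]{TT}. So a non-zero multiple of $(y,0)$ is the restriction
of a difference $[A]-[B]$ of vector bundles on the projective scheme
$Y\cup_DY$. Let $A_i$ and $B_i$ be their restrictions to the two copies of
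$Y$. Take $E_1=A_1\oplus B_2\oplus\cO^m$ and $E_2=A_2\oplus B_1\oplus\cO^m$.
\end{proof}

Although $Y$ need not lift, it can be made an exceptional divisor in such a
way that these bundles extend.

\begin{prop}\label{prop:model}
There exist a morphism $X\to X_0$ of integral schemes, projective and flat of
relative dimension $2m$ over $\fo$, an embedding of $Y$ as a Cartier divisor
in $X$, an effective Cartier divisor $H\subset X$, and vector bundles $E_1$,
$E_2$ of rank $e\ge m$ on $X$, such that:
\begin{enumerate}
\item $X$ is regular along $Y$, and $Y\setminus D'$ is open in $X_s$ for a
smooth ample divisor $D'\subset Y$;
\item $Y$ is the inverse image of a closed point $\fm\in X_0$, and
$X\setminus Y\simeq X_0\setminus\{\fm\}$;
\item $H$ is flat over $\fo$, and $E_1|_H\simeq E_2|_H$;
\item for some $N>0$ the line bundle $\cO(Y+NH)$ comes from $X_0$;
\item $(\ch E_1-\ch E_2)|_Y\in\Q^\times y\cdot\ch(A|_Y)$ for a line bundle $A$
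on $X$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{A parameter space.} Twist the bundles of Lemma \ref{lem:bundles} by a
power of $\cO(1)$, so that the sheaf of pairs of sections which agree on $D$
is globally generated. We obtain two maps from $Y$ to a Grassmannian $\Gr$,
which classify $E_1$ and $E_2$ and agree on $D$. Let $\cP$ be the blowup of
$\Gr\times\Gr\times\PP^r$, over $\fo$, along the product of the diagonal with
$\{\sigma=0\}$. It is smooth and projective. Let $\cP^\circ$ be the open
subset on which $\sigma$ generates the ideal of the exceptional divisor. The
two maps $\cP^\circ\to\Gr$ agree on $\{\sigma=0\}$. The centre of the blowup
pulls back to $D$ on $Y$, so $Y$ embeds in $\cP^\circ_s$.

The immersion $Y\subset\cP$ is regular, of codimension $c$ say. Its normal
bundle $\cN$ lies in an exact sequence
$0\to\cN_0\to\cN\to\cO_Y\to0$, in which $\cN_0$ is the normal bundle in
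$\cP_s$ and the last map is evaluation on $p$. Put $\cL=\cO_{\PP^r}(N)$, with
$N$ so large that
\[
H^1(Y,\cN_0\otimes\cL)=0,\qquad H^1(Y,\cN\otimes\cL^n)=0\quad(n\ge1).
\]
Choose $\tau\in H^0(Y,\cL)$ with smooth divisor $D'$ and with
$\tau|_D\ne0$.

Let $\cA=\Spec_{\cP}\bigoplus_{n\ge0}\cL^n$. Its zero section is defined by
the tautological section $\theta$ of $\cL^{-1}$. The products of $\theta$ with
the monomials of degree $N$ are functions $x=(x_1,x_2,\dots)$ on $\cA$. They
define a projective morphism $\cA\to\Spec\fo[x]$, and they generate the ideal
$(\theta)$.

\emph{A formal neighbourhood.} We construct compatible closed subschemes
$Y_n\subset\{\theta^n=0\}$, with $Y_1=Y$, each locally defined by $c$
equations. Given $Y_n$, one obtains $Y_{n+1}$ locally by lifting the
equations. These form a regular sequence together with $\theta$, so the local
choices of $Y_{n+1}$ are a torsor under $\cN\otimes\cL^n$. Hence there is a
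global choice. For $n=1$ the choices correspond to the sections $\lambda$ of
$\cN\otimes\cL$, the equations being $f=\theta\lambda(f)$ for $f$ in the ideal
of $Y$. We take $\lambda$ with $\lambda(p)=\tau$, so that $p=\theta\tau$ on
$Y_2$.

\emph{Algebraisation.} By Grothendieck's existence theorem the $Y_n$ come
from a closed subscheme of $\cA\otimes_{\fo[x]}\fo[[x]]$. Its closed points
lie in $Y$, and by the Artin--Rees lemma it is locally defined by $c$
equations. A subscheme with this last property descends to a finitely
presented $\fo[x]$-algebra. So we may apply approximation for the
henselisation of $\fo[x]$ along $(x)$ \cite[0AH5]{St}. It gives an \'etale
$\fo[x]$-algebra $B$ with $B/(x)=\fo$, and a closed subscheme
$X^\circ\subset\cA\otimes_{\fo[x]}B$, locally defined by $c$ equations, with
$X^\circ\cap\{\theta^2=0\}=Y_2$.

Along $Y$, these equations and $\theta$ are part of a regular system of
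parameters. Thus $X^\circ$ is regular of dimension $2m+1$ along $Y$, the
divisor of $\theta$ is $Y$, and $p/\theta$ restricts to $\tau$ on $Y$. This
gives (i). The divisor $H^\circ=\{\sigma=0\}$ is regular along the connected
scheme $D$, and $p$ is not zero on it there, since $\tau|_D\ne0$.

The morphism $X^\circ\to\Spec B$ is projective, and $Y$ is its fibre over the
point $(p,x)$. Shrinking $\Spec B$ around this point, we may assume that
$X^\circ$ and $H^\circ$ are integral and flat over $\fo$, that $X^\circ$ maps
into $\cP^\circ$, and that $\cL=\cO(-Y)$ is ample on $X^\circ$. As $\cL$ is
trivial away from $Y$, the morphism is finite over the complement of $V(x)$.
So the Stein factorisation $X^\circ\to X_0^\circ$ contracts $Y$ to a point
$\fm$ and is an isomorphism elsewhere.

\emph{Compactification.} Let $X_0$ be a projective closure of $X_0^\circ$,
and glue $X^\circ$ to $X_0\setminus\{\fm\}$ to obtain $X$. It is projective,
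because $\cO(-Y)$ is ample over $X_0$. We are free to blow up $X$ and $X_0$
simultaneously, away from $Y$ and $\fm$. After one such blowup the map
$X^\circ\to\cP$ extends to $X$. This extends $E_1$ and $E_2$, and gives (v).

The divisor $H_1=\{\sigma=0\}$ of $X$ may be larger than the closure $H$ of
$H^\circ$, and $H$ need not be Cartier. To remedy this, choose a section $f$
of an ample line bundle on $X_0$ which does not vanish at $\fm$ and which
annihilates the kernel of $\cO_{H_1}\to\cO_H$. Blow up the ideal
$(\sigma,f)$, and subtract the exceptional divisor from the pullback of $H_1$.
What remains is the Cartier divisor $\sigma/f=0$ in the chart
$\cO_X[\sigma/f]$. Its coordinate ring is a quotient of $\cO_X$. If $h$ is in
the ideal of $H$, then $hf\in(\sigma)$, so $h\in(\sigma/f)$. This divisor is
therefore a closed subscheme of the integral scheme $H$. It contains the
dense open subset $f\ne0$, so it equals $H$.

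We may thus assume that $H$ is Cartier. It is flat over $\fo$, and the two
maps to $\Gr$ agree on it by density, which gives (iii). Finally
$\theta\sigma^N$ is a function near $Y$ with divisor $Y+NH$, which gives (iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bdy}]
We first represent $y$ by a difference of two subschemes of $X$ which agree
along $H$.

\emph{Degeneracy loci.} Let $\cF\subset E_1\oplus E_2$ be the sheaf of pairs
which agree on $H$. After twisting by an ample line bundle we may assume that
it is globally generated. Put $n=e-m+1$. A choice of $n$ sections of $\cF$
gives maps $M_i\colon\cO^n\to E_i$; let $W_i$ be the subscheme where $M_i$ has
rank $<n$. Then
\begin{equation}\label{eq:agree}
W_1\cap H=W_2\cap H.
\end{equation}
From now on $\sigma$ denotes a local equation of $H$. In suitable local
frames $M_2=M_1+\sigma M'$, and as the sections vary the pair of matrices
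$(M_1,M')$ takes all values at any given closed point. Near a matrix of rank
$n-1$, the locus of rank $<n$ is the zero set of a smooth map $u$ to affine
$m$-space, given by the Schur complement. We write
$u(M_2)=u(M_1)+\sigma v$, so that $v$ is the value of $du$ on $M'$ modulo
$\sigma$. If the sections are general modulo $p$, then:
\begin{itemize}
\item[(1)] $M_i$ has rank $\ge n-1$ everywhere;
\item[(2)] $W_i\cap S$ is regularly immersed of codimension $m$ in $S$, for
$S=X_s$, $H_s$ and $Y$;
\item[(3)] $W_1\cap W_2\cap(X_s\setminus H)$ is finite;
\item[(4)] the vector $v$ is non-zero at every point of $W_1\cap H_s$.
\end{itemize}
Indeed $\dim X_s=2m$ and $\dim H_s=2m-1$, while the conditions involved in
(1), (3) and (4) have codimension $2m+2$, $2m$ and $2m$. For (2), the
universal locus of rank $n-1$ is smooth over $S$ of codimension $m$, hence
regularly immersed. By generic flatness over the space of sections, the same
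is true of its general fibre.

A regular sequence in a noetherian local ring may be permuted. So (2) shows
that $W_i$ is regularly immersed in $X$, and that local equations of $Y$ and
of $H$ are non-zero-divisors on $W_i$.

\emph{A double cover.} By \ref{prop:model}(iv) we can write
\begin{equation}\label{eq:lin}
\cO(Y+NH)\simeq\cO(T_1-T_2),
\end{equation}
where the $T_j=\{g_j=0\}$ are pulled back from very ample divisors on $X_0$.
Put $T=T_1+T_2$. For general $g_j$, the divisor $T$ misses $Y$ and the finite
set in (3), each $g_j$ is a non-zero-divisor on $W_1$ and $W_2$, and
\begin{equation}\label{eq:dims}
\dim(W_i\cap T_s)\le m-1,\qquad\dim(W_i\cap H\cap T_s)\le m-2.
\end{equation}

Let $J_i$ be the ideal of $W_i$, and let $w$ be a closed point of
$W_i\cap T$. Consider the image of $J_1\cap J_2$ in the $m$-dimensional space
$J_i\otimes k(w)$. If $w\notin H$ it is everything, because $w$ lies on only
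one of $W_1$ and $W_2$. If $w\in H$ it has dimension at least $m-1$. Indeed
$J_1=(u_1,\dots,u_m)$ and $J_2=(u_1+\sigma v_1,\dots,u_m+\sigma v_m)$ near
$w$, with $v_1$, say, a unit; and the elements $v_1u_j-v_ju_1$ for
$2\le j\le m$ lie in both ideals.

Let $J_0\subset\cO_{X_0}$ be the ideal of functions whose pullback vanishes on
$W_1$, $W_2$ and $Y$. Away from $\fm$ it equals $J_1\cap J_2$. Choose $b>0$
such that $J_0\otimes\cM^2$ is globally generated on $X_0$, where
$\cM=\cO(bT)$, and put $g=(g_1g_2)^b$. Comparing the ranks just found with
\eqref{eq:dims}, we see that a general section $G$ of $J_0\otimes\cM^2$
satisfies
\begin{equation}\label{eq:G}
G\ne0\text{ in }J_i\otimes k(w)\quad
\text{for $i=1,2$ and all closed $w\in W_i\cap T$}.
\end{equation}
Define $\Xt$, in the total space of $\cM$ over $X$, by the equation
\[
z(z-g)=G.
\]
It is finite and flat over $X$. On $Y$ the section $G$ vanishes and $g$ is
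invertible. So the cover is \'etale along $Y$, and the inverse image of $Y$ is
$\Yt=Y_+\sqcup Y_-$, where $z=0$ and $z=g$ respectively. This proves (i).

In the same way, $z=0$ and $z=g$ define two copies $W_i^+$ and $W_i^-$ of
$W_i$ in $\Xt$. We claim that they are regularly immersed. At a closed point,
the ideal of $W_i^+$ in the total space of $\cM$ is generated by a regular
sequence, made up of $z$ and generators of $J_i$. The element $z(z-g)-G$ is
part of a minimal set of generators of this ideal: either $g$ is a unit, or
\eqref{eq:G} applies. Every minimal set of generators is again a regular
sequence, and the claim follows. The case of $W_i^-$ is symmetric.

\emph{The class.} The structure sheaves of the $W_i^\pm$ are therefore perfect
complexes, and we may put
\[
\gamma=[\cO_{W_1^+}]-[\cO_{W_1^-}]-[\cO_{W_2^+}]+[\cO_{W_2^-}]\in K_0\Xt.
\]
For $S=H$, $T_1$ or $T_2$, the product $\gamma\cdot(1-[\cO(-S)])$ is the same
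alternating sum of the parts of the $W_i^\pm$ lying over $S$. It vanishes in
each case. Over $H$ the terms with $i=1$ cancel those with $i=2$, by
\eqref{eq:agree}. Over $T_j$ we have $g=0$, so $W_i^+$ and $W_i^-$ coincide.
Thus $\gamma$ is fixed by $\cO(H)$, $\cO(T_1)$ and $\cO(T_2)$, and
\eqref{eq:lin} gives
\begin{equation}\label{eq:dies}
\gamma\cdot[\cO_{\Yt}]=\gamma\cdot(1-[\cO(-Y)])=0.
\end{equation}

The restriction of $\gamma$ to $Y_\pm$ is $\pm\eta$, where
$\eta=[\cO_{W_1\cap Y}]-[\cO_{W_2\cap Y}]$. By the Eagon--Northcott
resolution, $\ch\cO_{W_i\cap Y}$ is a universal polynomial in the components
of $\ch(E_i|_Y)$, with leading term $c_m(E_i|_Y)$. The coefficient of $\ch_m$
in $c_m$ is non-zero. So \ref{prop:model}(v) gives $\ch\eta=y\epsilon$, where
$\epsilon$ is a polynomial with non-zero constant term in Chern classes of
bundles on $X$. The image of $K_0X$ in $CH^*(Y)$ is a subring stable under the
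Adams operations, so it is graded and contains $\epsilon^{-1}$. Multiply
$\gamma$ by a lift of $\epsilon^{-1}$. Then \eqref{eq:dies} still holds, and
$\gamma|_{\Yt}=(y,-y)$.

Since $\Xt$ is regular along $\Yt$, the localisation sequence \cite[7.4]{TT}
reads
\[
K_1(\Xt\setminus\Yt)\longrightarrow K_0\Yt\longrightarrow K_0\Xt.
\]
By \eqref{eq:dies} and the projection formula, $(y,-y)$ maps to zero on the
right. This proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:support}]
Take $\Xt$, $D'$ and $\xi$ from Theorem \ref{thm:bdy}, and regard $\Xt$ as a
scheme over $\Z_{(p)}$. Altering each of its irreducible components
\cite[8.2]{dJ}, we obtain $\phi\colon X'\to\Xt$ with $X'$ regular, projective
and flat. Put $U=X'_\Q$ and $x=\phi^*\xi\in K_1U$.

We claim that $x$ is unramified. Let the superscript $sh$ denote base change
to the strict henselisation of $\Z_{(p)}$. Consider a component
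\[
\xi_n\in H^{2n-1}((\Xt\setminus\Yt)^{sh},\Ql(n))
\]
of the Chern character of $\xi$. Its boundary in cohomology with supports in
$\Yt$ may be computed in a regular neighbourhood of $\Yt$. By purity and the
Riemann--Roch theorem \cite{Gi}, this boundary is a multiple of the cohomology
class of $(y,-y)$, so it is zero. Hence $\xi_n$ comes from
$H^{2n-1}(\Xt^{sh},\Ql(n))$. By proper base change and \cite{De}, this group
has weights $<0$. The image of $\xi_n$ in $H^{2n-1}(U^{sh},\Ql(n))$ is fixed
by Frobenius, so it vanishes. Therefore $\rho(x)=0$.

By (Unr), $x$ extends to $X'$. So $\partial x=0$ in $K'_0(X'_s)$, and
$\partial\phi_*x=0$ in $K'_0(\Xt_s)$. Restrict to a regular open subset of
$\Xt$ whose special fibre is $V=Y_+\setminus D'$. There $R\phi_*\cO$ is a
perfect complex of positive rank, and the projection formula gives
\[
0=(\partial\phi_*x)|_V=y|_V\cdot[R\phi_*\cO]|_V.
\]
The last factor is a unit in $K_0V$. So $y|_V=0$, and $y$ comes from $D'$.
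\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} Y. Andr\'e, B. Kahn: \emph{Nilpotence, radicaux et structures
mono\"\i dales}. Rend. Sem. Mat. Univ. Padova \textbf{108} (2002), 107--291

\bibitem{Ao} K. Aoki: \emph{The weight complex functor is symmetric
monoidal}. arXiv:1904.01384

\bibitem{Ar} M. Artin: \emph{Algebraization of formal moduli II}. Ann. of
Math. \textbf{91} (1970), 88--135

\bibitem{AyT} J. Ayoub: \emph{Les six op\'erations de Grothendieck et le
formalisme des cycles \'evanescents dans le monde motivique II}. Ast\'erisque
\textbf{315} (2007)

\bibitem{AyC} --- : \emph{The motivic vanishing cycles and the conservation
conjecture}. In: Algebraic cycles and motives, vol.~1, London Math. Soc.
Lecture Notes \textbf{343} (2007), 3--54

\bibitem{AyE} --- : \emph{La r\'ealisation \'etale et les op\'erations de
Grothendieck}. Ann. Sci. \'Ec. Norm. Sup. \textbf{47} (2014), 1--145

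\bibitem{BeH} A. A. Beilinson: \emph{Height pairing between algebraic
cycles}. Contemp. Math. \textbf{67}, 1--24

\bibitem{BHM} B. Bhatt, M. Hochster, L. Ma: \emph{Lim Cohen--Macaulay
sequences of modules}. arXiv:2410.18372

\bibitem{BGV} F. Binda, M. Gallauer, A. Vezzani: \emph{Motivic monodromy and
$p$-adic cohomology theories}. arXiv:2306.05099

\bibitem{BK} S. Bloch, K. Kato: \emph{$L$-functions and Tamagawa numbers of
motives}. The Grothendieck Festschrift, vol.~I, 333--400, Birkh\"auser, 1990

\bibitem{Bo} M. V. Bondarko: \emph{Weight structures vs.\ $t$-structures;
weight filtrations, spectral sequences, and complexes (for motives and in
general)}. J. $K$-Theory \textbf{6} (2010), 387--504

\bibitem{BoZ} --- : \emph{$\Z[1/p]$-motivic resolution of singularities}.
Compositio Math. \textbf{147} (2011), 1434--1446

\bibitem{BoK} --- : \emph{Conservativity of realizations implies that
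numerical motives are Kimura-finite and motivic zeta functions are rational}.
arXiv:1807.10791

\bibitem{CD} D.-C. Cisinski, F. D\'eglise: \emph{Triangulated categories of
mixed motives}. Springer, 2019

\bibitem{Co} C. Consani: \emph{Double complexes and Euler $L$-factors}.
Compositio Math. \textbf{111} (1998), 323--358

\bibitem{De} P. Deligne: \emph{La conjecture de Weil II}. Publ. Math. IHES
\textbf{52} (1980), 137--252

\bibitem{Ge} T. Geisser: \emph{Tate's conjecture, algebraic cycles and
rational $K$-theory in characteristic $p$}. $K$-Theory \textbf{13} (1998),
109--122

\bibitem{Gi} H. Gillet: \emph{Riemann--Roch theorems for higher algebraic
$K$-theory}. Advances in Math. \textbf{40} (1981), 203--289

\bibitem{JN} U. Jannsen: \emph{Motives, numerical equivalence, and
semi-simplicity}. Invent. Math. \textbf{107} (1992), 447--452

\bibitem{dJ} A. J. de Jong: \emph{Smoothness, semi-stability and
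alterations}. Publ. Math. IHES \textbf{83} (1996), 51--93

\bibitem{Ka} B. Kahn: \emph{\'Equivalences rationnelle et num\'erique sur
certaines vari\'et\'es de type ab\'elien sur un corps fini}. Ann. Sci. \'Ec.
Norm. Sup. \textbf{36} (2003), 977--1002

\bibitem{KM} N. Katz, W. Messing: \emph{Some consequences of the Riemann
hypothesis for varieties over finite fields}. Invent. Math. \textbf{23}
(1974), 73--77

\bibitem{Ki} S.-I. Kimura: \emph{Chow groups are finite dimensional, in some
sense}. Math. Annalen \textbf{331} (2005), 173--201

\bibitem{KA} S. Kleiman, A. Altman: \emph{Bertini theorems for hypersurface
sections containing a subscheme}. Comm. Algebra \textbf{7} (1979), 775--790

\bibitem{Mi} S. Mildenhall: \emph{Cycles in a product of elliptic curves, and
a group analogous to the class group}. Duke Math. J. \textbf{67} (1992),
387--406

\bibitem{SI} A. J. Scholl: \emph{Integral elements in $K$-theory and products
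of modular curves}. In: The arithmetic and geometry of algebraic cycles, NATO
Sci. Ser. C \textbf{548} (2000), 467--489

\bibitem{SII} --- : \emph{Integral elements of $K$-theory and products of
modular curves II}. arXiv:0710.5453

\bibitem{So} C. Soul\'e: \emph{Groupes de Chow et $K$-th\'eorie de
vari\'et\'es sur un corps fini}. Math. Annalen \textbf{268} (1984), 317--345

\bibitem{Sp} M. Spie\ss: \emph{On indecomposable elements of $K_1$ of a
product of elliptic curves}. $K$-Theory \textbf{17} (1999), 363--383

\bibitem{Sr} R. Sreekantan: \emph{Higher Chow cycles on an Abelian surface and
a non-Archimedean analogue of the Hodge-$\mathcal D$-conjecture}.
arXiv:1102.1701

\bibitem{St} \emph{The Stacks project}. \texttt{stacks.math.columbia.edu}

\bibitem{TT} R. W. Thomason, T. Trobaugh: \emph{Higher algebraic $K$-theory of
schemes and of derived categories}. The Grothendieck Festschrift, vol.~III,
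247--435, Birkh\"auser, 1990
\end{thebibliography}
\end{document}
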